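\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\newcommand{\mc}{\mathcal}
\renewcommand{\epsilon}{\varepsilon}

\title{Isotopy classes of large symplectic polydisks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In dimension four, symplectic embeddings of an ellipsoid into a ball are unique up to isotopy (proved by McDuff), while embeddings of a polydisk are often knotted. The known results for polydisks give only lower bounds on the number of isotopy classes. We determine all isotopy classes of embeddings of a convex toric domain into the open ball of capacity $3$, provided that the domain contains the cube of capacity $1$. Every such embedding is isotopic to one that factors through an ellipsoid from the Fibonacci staircase, and this ellipsoid is a complete invariant. We also show that the two embeddings of a polydisk into a cube distinguished by Floer-Hofer-Wysocki are the only ones, when the polydisk has at least two thirds of the size of the cube. The proofs use the case of equality in the genus bound from Hutchings' ``Beyond ECH capacities''.
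\end{abstract}

\section{Introduction}

\subsection{Earlier work on knotted embeddings}

Once a domain is known to embed symplectically into another, one can ask in how many ways it does so. We study this problem for toric domains in $\C^2$. Write $\mu(z)=(\pi|z_1|^2,\pi|z_2|^2)$, and for a region $\Omega\subset\R^2_{\ge0}$ let $X_\Omega=\mu^{-1}(\Omega)$. We call $\Omega$ and $X_\Omega$ {\em convex\/} if $\Omega$ is the region under the graph of a nonincreasing concave function $f:[0,A]\to\R_{\ge0}$ with $f(0)>0$. A right triangle with legs $a,b$ gives the ellipsoid $E(a,b)$, and a rectangle gives the polydisk $P(a,b)$. The ball is $B(c)=E(c,c)$, and $P(c,c)$ is called a cube.

By an {\em embedding\/} of $X_\Omega$ into an open set $U$ we mean a symplectic embedding of a neighborhood of $X_\Omega$. An {\em isotopy\/} is a smooth path of embeddings defined on a common neighborhood. Since $X_\Omega$ is star-shaped, every isotopy is induced by a compactly supported Hamiltonian isotopy of $U$. Let $\pi_0(X_\Omega,U)$ denote the set of isotopy classes.

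McDuff \cite{mcd} proved that $\pi_0(E(a,b),\op{int}B(c))$ has at most one element. Cristofaro-Gardiner \cite{cg} extended this to concave toric domains in convex ones. Polydisks behave differently. Let $\iota$ denote an inclusion, and let $r(z_1,z_2)=(z_2,z_1)$. Floer-Hofer-Wysocki \cite{fhw} showed that
\begin{equation}
\label{eqn:fhw}
[\iota]\neq[r\circ\iota]\ \mbox{ in }\pi_0(P(a,b),\op{int}P(c,c))\qquad\mbox{if } a,b<c<a+b.
\end{equation}
Hind \cite{hind} found non-isotopic polydisks by folding. Gutt-Usher \cite{gu} produced knotted embeddings of many convex toric domains by factoring through an ellipsoid. Brendel-Mikhalkin-Schlenk \cite{bms} used exotic Lagrangian tori to show that the size of $\pi_0(P(1,1),\op{int}B(c))$ tends to infinity as $c$ increases to $3$, and is infinite for $c=3$. Coyne \cite{coyne} recently used embedded contact homology (ECH) to distinguish $\iota$ from $r\circ\iota$ for convex toric domains.

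All of these results distinguish embeddings. We know of no earlier result which bounds the number of classes from above, for a polydisk that embeds in a given ball or cube.

\subsection{Counting isotopy classes}

Define positive integers $g_k$ for $k\in\Z$ by
\[
g_0=g_1=1,\qquad g_{k-1}+g_{k+1}=3g_k.
\]
These are the odd index Fibonacci numbers $\ldots,13,5,2,1,1,2,5,13,\ldots$.

\begin{theorem}
\label{thm:polydisk}
Let $a\ge b>0$ and $c\le 3b$. Then $\pi_0(P(a,b),\op{int}B(c))$ is in bijection with
\[
\left\{k\in\Z \;\big|\; g_k^2a+g_{k+1}^2b<g_kg_{k+1}c\right\}.
\]
In particular, there is exactly one class if and only if $a+b<c\le(a+4b)/2$.
\end{theorem}

\begin{corollary}
\label{cor:cube}
The number of isotopy classes of embeddings of $P(1,1)$ into $\op{int}B(c)$ is
\begin{itemize}
\item $1$ if $2<c\le 5/2$,
\item $3$ if $5/2<c\le 29/10$,
\item $2k+1$ if $k\ge0$ and $3-\frac{1}{g_kg_{k+1}}<c\le 3-\frac{1}{g_{k+1}g_{k+2}}$.
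\end{itemize}
For $c=3$ the classes are indexed by $\Z$.
\end{corollary}

We also obtain a converse to \eqref{eqn:fhw}.

\begin{theorem}
\label{thm:two}
If $2c/3\le a,b<c$, then $\pi_0(P(a,b),\op{int}P(c,c))$ has exactly two elements, namely $[\iota]$ and $[r\circ\iota]$.
\end{theorem}

The constant $2/3$ is optimal. For $c/2<a<2c/3$, Gutt-Usher \cite{gu} give an embedding of $P(a,a)$ into $\op{int}P(c,c)$ which is in neither class.

\subsection{Embeddings of large convex toric domains}

These results are special cases of two theorems about arbitrary convex toric domains. Let
\[
v_k=(g_k^2,g_{k+1}^2),\qquad e_k=g_kg_{k+1},\qquad T_k=\{\mu\in\R^2_{\ge0}\mid\langle v_k,\mu\rangle\le 3e_k\}.
\]
The ellipsoid $X_{T_k}$ has the same volume as $B(3)$. McDuff-Schlenk \cite{ms} proved that $X_{\lambda T_k}$ embeds into $\op{int}B(3)$ for every $\lambda<1$, and this embedding is unique up to isotopy by \cite{mcd}.

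Write $h_\Omega(v)=\max_{\mu\in\Omega}\langle v,\mu\rangle$, and define
\[
\mc{K}(\Omega)=\{k\in\Z\mid h_\Omega(v_k)<3e_k\}.
\]
If $k\in\mc{K}(\Omega)$, then $\Omega\subset\lambda T_k$ for $\lambda$ close to $1$. Restricting the embedding of $X_{\lambda T_k}$ gives a class $[\varphi_k]\in\pi_0(X_\Omega,\op{int}B(3))$, which does not depend on $\lambda$.

\begin{theorem}
\label{thm:ball}
Let $\Omega$ be convex with $(1,1)\in\Omega$. Then $k\mapsto[\varphi_k]$ is a bijection
\[
\mc{K}(\Omega)\longrightarrow\pi_0(X_\Omega,\op{int}B(3)).
\]
In particular, $X_\Omega$ embeds into $\op{int}B(3)$ if and only if $\mc{K}(\Omega)\neq\emptyset$.
\end{theorem}

\begin{theorem}
\label{thm:cube}
Let $\Omega$ be convex with $(4/3,4/3)\in\Omega$. If $X_\Omega$ embeds into $\op{int}P(2,2)$, then $\Omega\subset[0,2)^2$, and every embedding is isotopic to exactly one of $\iota$ and $r\circ\iota$.
\end{theorem}

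\begin{remark}
For polydisks, the existence criterion in Theorem~\ref{thm:ball} was already known from \cite{hl,beyond}. The new content is the classification. We prove nothing about domains which do not contain $P(1,1)$. For instance, we do not know whether a small cube can be knotted in a large ball.
\end{remark}

The starting point of the proofs is the method of Hutchings \cite{beyond}. He considers holomorphic curves in the complement of an embedded convex toric domain. Their ends are encoded by a lattice polygon $\Lambda$, with sides of lengths $x$ and $y$ along the axes. He shows that multiple covers can be controlled, because the short elliptic Reeb orbits have small positive rotation. He then observes that nonnegativity of the genus of a curve of degree $e$ forces
\[
x+y\ge 3e-1.
\]
When $(1,1)\in\Omega$, positivity of area gives the opposite inequality. Thus all of the curves have genus zero and bounded degree. If the total degree is large, then some type of curve is repeated, and it must be a plane of degree $e_k$ with a single end of type $v_k$.

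We use this plane to build an isotopy, rather than as an obstruction. It moves in a circle of disjoint planes. Inflating along the whole circle preserves the torus action on $X_\Omega$, and deforms $\Omega$ towards $T_k$ through Minkowski sums.

Several other ingredients are borrowed. Inflation is due to Lalonde and McDuff, see \cite{def}. Circles of planes and their straightening were used for Lagrangian tori by Dimitroglou Rizell-Goodman-Ivrii \cite{dgi}. Our planes close up to the unicuspidal curves of Orevkov \cite{orevkov}, which McDuff-Siegel \cite{msi} related to the Fibonacci staircase. We produce ECH curves by neck stretching, as in \cite{elementary}.

In \S\ref{sec:calc} we deduce the applications from Theorems~\ref{thm:ball} and \ref{thm:cube}. In \S\ref{sec:review} we collect the facts about holomorphic curves that we need. In \S\ref{sec:curves} we find the planes, and in \S\ref{sec:inflation} we set up the inflation. The two main theorems are proved in \S\ref{sec:proof}.

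\section{Consequences of the main theorems}
\label{sec:calc}

\subsection{The Fibonacci triangles}

Write $t_k=g_{k+1}/g_k$, so that $T_k$ has legs $3t_k$ and $3/t_k$.

\begin{lemma}
\label{lem:fib}
\begin{description}
\item{(a)} Positive integers $p,q,e$ with $\gcd(p,q)=1$ satisfy $pq=e^2$ and $p+q=3e-1$ if and only if $(p,q)=v_k$ and $e=e_k$ for some $k$.
\item{(b)} The sequence $t_k$ is strictly increasing. Given $k$, if $\lambda<1$ is close enough to $1$, then $\lambda T_k\subset T_j$ only for $j=k$.
\end{description}
\end{lemma}

\begin{proof}
(a) The equations say that $p=a^2$, $q=b^2$ and $e=ab$, where $a^2+b^2+1=3ab$. The map $(a,b)\mapsto(b,3b-a)$ permutes the positive solutions, because $a(3b-a)=b^2+1$. If $a\neq b$, then this map or its inverse decreases $a+b$. If $a=b$ then $a=1$. So the solutions form the orbit of $(1,1)$, which consists of the pairs $(g_k,g_{k+1})$.

(b) We have $g_{k-1}g_{k+1}=g_k^2+1$, so $t_k>t_{k-1}$. If $\lambda T_k\subset T_j$ then $\lambda\le t_j/t_k\le\lambda^{-1}$.
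\end{proof}

\subsection{Polydisks}

\begin{proof}[Proof of Theorem~\ref{thm:polydisk}.]
Rescale so that $c=3$. Then $a\ge b\ge1$, and the bijection is given by Theorem~\ref{thm:ball}. The condition on $k$ is $a/t_k+bt_k<3$. The left side is convex in $t_k$, so the solutions form an interval in $\Z$.

Suppose that $k>0$ is a solution and $0$ is not. Then $a\ge 3-b$, so $b(t_k^2-1)<3(t_k-1)$. This gives $b<3/(t_k+1)\le1$, a contradiction. The case $k<0$ is symmetric. So there is exactly one solution if and only if $0$ is a solution and $\pm1$ are not. Since $a\ge b$, this means that $a+b<3$ and $a+4b\ge6$.
\end{proof}

Corollary~\ref{cor:cube} follows because $g_k^2+g_{k+1}^2=3e_k-1$ and $e_{-k}=e_k$. Theorem~\ref{thm:two} is Theorem~\ref{thm:cube} for a rectangle, after rescaling.

\section{Review of holomorphic curves}
\label{sec:review}

Let $(M,\omega)$ be either $\C P^2$ with lines of area $3$, or $S^2\times S^2$ with both factors of area $2$. In both cases $[\omega]=c_1(M)$. Let $D$ be the line at infinity, or the union of $S^2\times\{\infty\}$ and $\{\infty\}\times S^2$, respectively. Then $U=M\setminus D$ is $\op{int}B(3)$ or $\op{int}P(2,2)$. On $\C^2$ we use the angles $\theta_j=\arg(z_j)/2\pi$, the form $\lambda_0=\sum\mu_jd\theta_j$, and $\omega_0=d\lambda_0$.

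\subsection{Reeb orbits and polygons}

\begin{definition}
Let $L\ge2$. A convex region $\Omega$ is {\em $L$-round\/} if $f$ is smooth, $f''<0$, $f(A)=0$, and $f'(0)$ and $f'(A)$ are irrational with
\[
-L^{-2}<f'(0)<0,\qquad f'(A)<-L^2.
\]
\end{definition}

For any convex $\Omega$, any $L$, and any $1<s<s'$, there is an $L$-round region between $s\Omega$ and $s'\Omega$.

Let $\Omega$ be $L$-round and let $Y=\partial X_\Omega$. The contact form $\lambda_0|_Y$ is Morse-Bott, and its simple Reeb orbits are as follows, cf.\ \cite[\S5.3]{beyond}.
\begin{itemize}
\item The circles $z_2=0$ and $z_1=0$ are nondegenerate elliptic orbits, with rotation angles in $(0,L^{-2})$. We say that they have {\em types\/} $(1,0)$ and $(0,1)$.
\item Let $p,q$ be coprime positive integers such that $(p,q)$ is normal to the graph of $f$ at a point $\mu_*$. Then the torus $\mu^{-1}(\mu_*)$ is foliated by a circle of orbits in the direction $p\partial_{\theta_1}+q\partial_{\theta_2}$. These have {\em type\/} $(p,q)$.
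\end{itemize}
An orbit of type $(p,q)$ has action $h_\Omega(p,q)$. We trivialize the contact structure by the other coordinate along the first two orbits, and by the direction tangent to the torus along the rest. Call this trivialization $\tau$.

An {\em orbit set\/} $\alpha$ is a finite sum of simple orbits with positive multiplicities. Let $\mc{A}(\alpha)$ be its total action and $m(\alpha)$ its total multiplicity. To an orbit of type $(p,q)$ we associate the convex hull of $(0,0)$, $(q,0)$ and $(0,p)$. Let $\Lambda(\alpha)$ be the Minkowski sum of these sets over $\alpha$, with multiplicities. Define $c(\alpha)$ and $Q(\alpha,\alpha')$ by extending the formulas
\[
c=p+q,\qquad Q=\max(pq',p'q)
\]
linearly and bilinearly. Then $Q$ is the linking number in $Y$, computed using a pushoff by $\tau$, and $c$ is the relative first Chern class. Also $c(\alpha)$ is the sum of the lengths of the sides of $\Lambda(\alpha)$ on the axes, and $Q(\alpha,\alpha)=2\op{Area}\Lambda(\alpha)$. Let $N(\alpha)$ be the number of lattice points in $\Lambda(\alpha)$. By Pick's formula,
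\begin{equation}
\label{eqn:pick}
2(N(\alpha)-1)=Q(\alpha,\alpha)+c(\alpha)+m(\alpha).
\end{equation}

\subsection{Winding and adjunction}

The ends of somewhere injective holomorphic curves at a simple orbit $\gamma$ form braids around $\gamma$. By Siefring \cite{siefring}, the difference between two strands is asymptotic to an eigenfunction of the asymptotic operator of a cover of $\gamma$. The eigenvalue is negative at a positive end, and positive at a negative end. The winding number of an eigenfunction is monotone in the eigenvalue, and each value is taken twice \cite{hwz}.

For the two elliptic orbits, all covers have Conley-Zehnder index at least $1$, with equality up to multiplicity $L^2$. For an orbit in a torus, the condition $f''<0$ implies that the two eigenvalues with winding number zero are $0$ and a negative number. We conclude:

\begin{description}
\item{(W)} With respect to $\tau$, two strands have relative winding number at least $1$ at negative ends. They have relative winding number at most $0$ at positive ends of multiplicity at most $L$.
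\end{description}

This is the Morse-Bott form of the ``$L$-positivity'' in \cite{beyond}. It implies that a negative end of multiplicity $m$ has writhe at least $m-1$, and that two negative ends at the same simple orbit link positively. At positive ends of multiplicity at most $L$, writhes and linking numbers are nonpositive.

We will also use the relative adjunction formula \cite[\S3.3]{bn} for a somewhere injective curve,
\begin{equation}
\label{eqn:adj}
c_\tau=\chi+Q_\tau+w_+-w_--2\delta.
\end{equation}
Here $w_\pm$ are the total writhes at the positive and negative ends, and $\delta\ge0$ vanishes if and only if the curve is embedded.

\subsection{Curves outside, inside, and in between}

Let $\varphi$ be an embedding of $X_\Omega$ into $U$, where $\Omega$ is $L$-round. Let
\[
W=\big(M\setminus\varphi(\op{int}X_\Omega)\big)\cup_Y\big((-\infty,0]\times Y\big).
\]
An almost complex structure $J$ on $W$ is {\em admissible\/} if it is $\omega$-compatible on the compact part, $\lambda_0$-compatible and cylindrical on the end, and standard near $D$. The space of admissible $J$ is connected.

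Let $C$ be a finite energy $J$-holomorphic curve in $W$ with negative ends at the orbit set $\alpha$. Capping it off in $\varphi(X_\Omega)$ gives a class $[C]\in H_2(M)$. When $M=\C P^2$ this class is the {\em degree\/} of $C$. Define
\[
c(C)=c_1([C])-c(\alpha),\quad m(C)=m(\alpha),\quad Q(C,C')=[C]\cdot[C']-Q(\alpha,\alpha').
\]
These are the relative Chern class, the total multiplicity of the ends, and the relative intersection number.

\begin{lemma}
\label{lem:basic}
\begin{description}
\item{(a)} If $C$ is a curve in $W$ with ends $\alpha$, then $\mc{A}(\alpha)\le c_1([C])$.
\item{(b)} If $C$ is irreducible and somewhere injective, of genus $g$, then
\[
Q(C,C)\ge c(C)+m(C)-2+2g+2\delta.
\]
\item{(c)} If $C,C'$ are distinct, irreducible and somewhere injective, then $Q(C,C')\ge0$. If equality holds, then they are disjoint and have no ends at the same simple orbit.
\item{(d)} Let $B$ be a somewhere injective curve in the completion of $X_\Omega$, possibly disconnected, with positive ends $\beta$, where $c(\beta)\le L$. Then its Fredholm index, with the ends free to move, is at most $2(N(\beta)-1)$.
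\item{(e)} If there is a curve in $\R\times Y$ with positive ends $\alpha_+$ and negative ends $\alpha_-$, where $c(\alpha_\pm)\le L$, then $\Lambda(\alpha_-)\subset\Lambda(\alpha_+)$.
\end{description}
\end{lemma}

\begin{proof}
(a) The difference $\omega([C])-\mc{A}(\alpha)$ is the integral of $\omega$ over the compact part of $C$ plus the integral of $d\lambda_0|_Y$ over the rest. Both are nonnegative.

(b) If $C$ has $s$ ends, then $\chi=2-2g-s$, and $w_-\ge m(C)-s$ by (W). Now apply \eqref{eqn:adj}.

(c) The number $Q(C,C')$ is the algebraic count of intersections plus the linking numbers of ends at common orbits. Apply intersection positivity and (W).

(d) If $B$ has $s$ ends, then each contributes $1$ to the Conley-Zehnder term, so the index is $-\chi+2c(\beta)+s$. By \eqref{eqn:adj} and (W) we have $-\chi\le Q(\beta,\beta)-c(\beta)$. Since $s\le m(\beta)$, the claim follows from \eqref{eqn:pick}.

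(e) Let $\gamma$ be an orbit of a type $v$ which does not occur in $\alpha_\pm$. The curve has intersection number $Q(\alpha_+,\gamma)-Q(\alpha_-,\gamma)\ge0$ with $\R\times\gamma$, and $Q(\alpha_\pm,\gamma)=h_{\Lambda(\alpha_\pm)}(v)$. By continuity,
\[
h_{\Lambda(\alpha_-)}(v)\le h_{\Lambda(\alpha_+)}(v)
\]
for all positive $v$ with $L^{-2}\le v_2/v_1\le L^2$. This range includes the normals to the slanted edges of $\Lambda(\alpha_+)$. Moreover $h_{\Lambda(\alpha_\pm)}(1,0)$ is the integer part of $h_{\Lambda(\alpha_\pm)}(1,L^{-2})$. So the inequality holds for $v=(1,0)$ as well, and likewise for $v=(0,1)$.
\end{proof}

\section{Planes in the complement of a large domain}
\label{sec:curves}

In this section $\Omega$ is $L$-round and $(1,1)\in\op{int}\Omega$. Hence $\mc{A}(\alpha)>c(\alpha)$ for every nonempty orbit set $\alpha$. By Lemma~\ref{lem:basic}(a), every nonconstant curve $C$ in $W$ satisfies
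\begin{equation}
\label{eqn:positive}
c(C)\ge1.
\end{equation}
In particular, Lemma~\ref{lem:basic}(b) gives $Q(C,C)\ge m(C)-1\ge0$ when $C$ is irreducible, somewhere injective, and not closed.

\subsection{Equality in the genus bound}

Let $F_1=[S^2\times\{pt\}]$ and $F_2=[\{pt\}\times S^2]$.

\begin{proposition}
\label{prop:key}
Let $Z\in H_2(M)$ be either $d>0$ times the class of a line, or $F_1+F_2$. Suppose that $L\ge c_1(Z)$. Then for every admissible $J$ there are distinct irreducible somewhere injective curves $C_j$ in $W$, and positive integers $n_j$, with $\sum n_j[C_j]=Z$, such that:
\begin{itemize}
\item $c(C_j)=1$ for each $j$.
\item $Q(C_i,C_j)=0$ if $i\neq j$.
\item $Q(C_j,C_j)=0$ if $n_j>1$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\nu=(Z\cdot Z+c_1(Z))/2$. For every compatible almost complex structure on $M$, and any $\nu$ points, there is a closed holomorphic curve in the class $Z$ through these points, possibly reducible and with multiplicities \cite{gromov,taubes}. The genera of the underlying simple curves are bounded by adjunction.

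Extend the cylindrical part of $J$ to an almost complex structure on the completion of $X_\Omega$ which is generic in $\op{int}X_\Omega$. Choose $\nu$ generic points in $\op{int}X_\Omega$, and stretch the neck along $\varphi(Y)$. By \cite{behwz}, a subsequence of the curves through these points converges to a building.

The top level lies in $W$. Write it as a current $\sum n_jC_j$, with total orbit set $\alpha$. We have $\mc{A}(\alpha)\le L$, and action decreases down the building. So every orbit set between levels has $c\le L$.

In the bottom level, take the simple curves underlying the components that contain the $\nu$ points. Let $\beta$ be their total orbit set. By genericity their total index is at least $2\nu$. Lemma~\ref{lem:basic}(d),(e) then gives $\nu\le N(\beta)-1\le N(\alpha)-1$. By \eqref{eqn:pick}, this says that the ECH index
\[
I=\big(Z\cdot Z-Q(\alpha,\alpha)\big)+\big(c_1(Z)-c(\alpha)\big)-m(\alpha)
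\]
of the top level is nonpositive. Writing $Q_{ij}=Q(C_i,C_j)$, we have
\[
I=\sum_{i\neq j}n_in_jQ_{ij}+\sum_j(n_j^2-n_j)Q_{jj}+\sum_jn_j\big(Q_{jj}+c(C_j)-m(C_j)\big).
\]
The terms of the first sum are nonnegative by Lemma~\ref{lem:basic}(c). For the second sum, we saw that $Q_{jj}\ge0$ if $C_j$ has ends. If $C_j$ is closed, then $c(C_j)\ge2$, because $c_1(M)$ is divisible by $3$ or $2$, and so again $Q_{jj}\ge0$ by Lemma~\ref{lem:basic}(b). In the third sum, Lemma~\ref{lem:basic}(b) and \eqref{eqn:positive} give
\[
Q_{jj}+c(C_j)-m(C_j)\ge 2\big(c(C_j)-1+g(C_j)\big)\ge0.
\]
Thus every term vanishes, and the three conclusions follow.
\end{proof}

Note that by Lemma~\ref{lem:basic}(b), if $c(C)=1$ and $Q(C,C)=0$, then $C$ is an embedded plane whose end is at a simple orbit.

\subsection{Fibonacci planes}

For the rest of this section let $M=\C P^2$.

\begin{definition}
A {\em $k$-plane\/} is a $J$-holomorphic plane in $W$ of degree $e_k$, asymptotic to a simple orbit of type $v_k$.
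\end{definition}

By Lemma~\ref{lem:fib}(a), a $k$-plane has $c=1$ and $Q=0$. In particular it is embedded.

\begin{proposition}
\label{prop:exists}
For each $\epsilon_0>0$ there is a number $L_0$ with the following property. If $L\ge L_0$ and $(1+\epsilon_0,1+\epsilon_0)\in\Omega$, then for each admissible $J$ there is a $k$-plane for some $k$ with $3e_k\le L$.
\end{proposition}

\begin{proof}
Let $C$ be a curve of degree $e$ with ends $\alpha$ and $c(C)=1$. By Lemma~\ref{lem:basic}(a),
\[
3e\ge\mc{A}(\alpha)\ge(1+\epsilon_0)c(\alpha)=(1+\epsilon_0)(3e-1).
\]
So $e\le\bar e$, where $\bar e$ depends only on $\epsilon_0$. Hence the number of possible pairs $(e,\Lambda(\alpha))$ is at most some $\bar n$, which also depends only on $\epsilon_0$.

Choose $d>\bar e\bar n$, let $L_0=3d$, and apply Proposition~\ref{prop:key} in degree $d$. Then $\sum n_j>\bar n$. So either some $n_j>1$, or two distinct curves $C_i,C_j$ have the same pair $(e,\Lambda)$. In the second case $Q(C_j,C_j)=Q(C_i,C_j)=0$. So in both cases some $C_j$ has $Q(C_j,C_j)=0$.

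This curve is a plane asymptotic to a simple orbit, of some type $(p,q)$, with $pq=e^2$ and $p+q=3e-1$. It is a $k$-plane by Lemma~\ref{lem:fib}(a).
\end{proof}

\begin{proposition}
\label{prop:family}
Suppose that $3e_k\le L$ and that a $k$-plane exists for some admissible $J$. Then for every admissible $J$:
\begin{description}
\item{(a)} Each orbit of type $v_k$ is the end of exactly one $k$-plane. These planes are disjoint and form a smooth embedding of $S^1\times\C$ into $W$.
\item{(b)} There is no $l$-plane with $l\neq k$.
\end{description}
\end{proposition}

\begin{proof}
We use three steps.

{\em Step 1: regularity.\/} This is a case of automatic transversality \cite{wendl}. Let $C$ be a $k$-plane. Its index, with the end free to move, is $1$. Its normal bundle has relative Chern class $c(C)-\chi(C)=0$.

Consider a nonzero element of the kernel of the normal deformation operator. Its zeros are positive, and their number is minus its winding number at the end. If it decayed at the end, then this winding number would be at least $1$, as in (W), which is impossible. So it converges to a nonzero tangent vector to the circle of orbits. Hence it has winding number zero and vanishes nowhere.

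It follows that the kernel has dimension at most one, so $C$ is regular. Thus $C$ persists under perturbations of $J$, the nearby $k$-planes form an immersed family, and the map to the circle of orbits is a local diffeomorphism.

{\em Step 2: compactness.\/} Let $J_n\to J$, and consider a building which is a limit of $J_n$-holomorphic $k$-planes. Its negative end is an orbit $\gamma$ of type $v_k$. Let $\alpha$ be the orbit set of its top level. As before, all orbit sets between levels have $c\le 3e_k\le L$. So $\Lambda(\alpha)\supset\Lambda(\gamma)$ by Lemma~\ref{lem:basic}(e). The top level therefore has total $c$ at most $3e_k-c(\gamma)=1$.

By \eqref{eqn:positive}, the top level is a single somewhere injective curve $C$. It satisfies $Q(C,C)\ge0$, so $2\op{Area}\Lambda(\alpha)\le e_k^2=2\op{Area}\Lambda(\gamma)$. Hence $\Lambda(\alpha)=\Lambda(\gamma)$, and $\alpha$ is a single orbit of type $v_k$. The lower levels then have no $d\lambda_0$-energy and are trivial. So the limit is a $k$-plane.

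{\em Step 3.\/} By Steps 1 and 2, the set of $J$ for which a $k$-plane exists is open and closed, so it contains every admissible $J$. For each $J$, the $k$-planes form a compact one-manifold. By Lemma~\ref{lem:basic}(c), distinct $k$-planes are disjoint and have distinct ends. This proves (a).

If $C$ is a $k$-plane and $C'$ is an $l$-plane with $l\neq k$, then
\[
Q(C,C')=e_ke_l-\max\left(g_k^2g_{l+1}^2,\;g_l^2g_{k+1}^2\right).
\]
The two numbers in the maximum have geometric mean $e_ke_l$, and they are distinct because $t_k\neq t_l$. So $Q(C,C')<0$, contradicting Lemma~\ref{lem:basic}(c).
\end{proof}

\section{Inflation of a convex toric domain}
\label{sec:inflation}

\subsection{Straightening the ends}

The {\em cone\/} over an orbit $\gamma\subset Y$ is the surface $\{tz\mid t>0,\ z\in\gamma\}\subset\C^2$. The next lemma adapts a construction from \cite{dgi}.

\begin{lemma}
\label{lem:straighten}
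Let $\Omega$ be $L$-round and let $\epsilon>0$. Consider either the circle of planes in Proposition~\ref{prop:family}(a), or a finite set of disjoint embedded planes in $W$ asymptotic to distinct simple orbits. Then there is $\rho\in(e^{-\epsilon},1)$, and a smooth family of disjoint embedded symplectic planes in $M\setminus\{\varphi(0)\}$, which agree with the given ones outside $\varphi(X_\Omega)$, and which in $\varphi(X_{\rho\Omega})$ are the cones over their asymptotic orbits.
\end{lemma}

\begin{proof}
Near $s=-\infty$, each plane is the graph of a section of the contact structure over a trivial half-cylinder. This section decays exponentially, together with its derivatives. The same holds for derivatives with respect to the parameter of the family, because the family is obtained from the implicit function theorem in exponentially weighted spaces.

Cut off these sections over $[s_0-1,s_0]$, so that they vanish for $s\le s_0-1$. If $s_0$ is very negative, then the new planes are still embedded and disjoint, and over this interval they are as $C^1$-close to trivial cylinders as we like.

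Choose a diffeomorphism $\sigma:(-\infty,0]\to(-\epsilon,0]$ with $\sigma(s)=s$ near $0$, and $\sigma'=\epsilon/2$ on $[s_0-1,s_0]$. The map $(s,y)\mapsto e^{\sigma(s)/2}y$ identifies the end of $W$ with $X_\Omega\setminus X_{e^{-\epsilon}\Omega}$. It pulls $\omega_0$ back to
\[
e^{\sigma}\left(\sigma'\,ds\wedge\lambda_0|_Y+d\lambda_0|_Y\right).
\]
This form is positive on $J$-complex lines. Over $[s_0-1,s_0]$ it is also positive on all tangent planes within a distance of the trivial cylinders that does not depend on $s_0$. So the new planes are symplectic for $s_0$ sufficiently negative. Take $\rho=e^{\sigma(s_0-1)}$, and continue the planes as cones through $X_{e^{-\epsilon}\Omega}$.
\end{proof}

We will also {\em bend\/} cones, as follows. Let $\Gamma$ be an embedded path in the open quadrant along which $\langle v,\mu\rangle$ has nonzero derivative, where $v\in\Z^2$ is primitive. The product of $\Gamma$ with a circle in the direction $v$ in the $\theta$-torus is a symplectic surface. A cone over an orbit of type $v$ is the case where $\Gamma$ is radial. We may replace the radial path by any other path of this kind.

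\subsection{The inflation lemma}

We use the following standard form of Moser's theorem, see e.g.\ \cite{mo}. Let $\omega_t$ be a path of cohomologous symplectic forms on $M$ starting at $\omega$, for which the components of $D$ are symplectic and orthogonal to each other. Then there is an isotopy $\psi_t$ of $M$, preserving each component of $D$, with $\psi_t^*\omega_t=\omega$. In particular, a path of symplectic embeddings into $(M\setminus D,\omega_t)$ gives an isotopy of embeddings into $U$.

Call a point of a convex region an {\em outer boundary point\/} if it is in the image of the boundary of the corresponding toric domain.

\begin{lemma}
\label{lem:inflate}
Let $\Omega'$ and $\Delta$ be convex regions, and let $\varphi$ be an embedding of $X_{\Omega'}$ into $U$. Let $F:\R^2_{\ge0}\to\Delta$ be a smooth map such that $F_j=0$ near $\{\mu_j=0\}$, and such that $\eta_F=d(F_1d\theta_1+F_2d\theta_2)$ is a semipositive $(1,1)$-form on $\C^2$. Suppose that:
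\begin{description}
\item{(i)} There is a closed $2$-form $\eta$ on $M$ with $\varphi^*\eta=\eta_F$ on $X_{\Omega'}$, such that $[\eta]=[\omega]$, $\eta\wedge\omega\ge0$, $\eta\wedge\eta\ge0$ and $\eta|_D\ge0$, and $\eta$ vanishes near the node of $D$, if there is one.
\item{(ii)} For each outer boundary point $\mu$ of $\Omega'$ there is a nonzero $v\in\R^2_{\ge0}$ with $\langle v,\mu\rangle=h_{\Omega'}(v)$ and $\langle v,F(\mu)\rangle=h_\Delta(v)$.
\end{description}
Then $\varphi$ is the start of a smooth family of symplectic embeddings
\[
\op{int}X_{\Omega_K}\longrightarrow U,\qquad \Omega_K=\frac{\Omega'+K\Delta}{1+K},\qquad K\ge0.
\]
\end{lemma}

\begin{proof}
By (i), the forms $\omega_K=(\omega+K\eta)/(1+K)$ are symplectic and satisfy the hypotheses of Moser's theorem. Let $\Psi_K:\C^2\to\C^2$ be the map which preserves the angles $\theta_j$ and acts on the quadrant by
\begin{equation}
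\label{eqn:Psi}
\mu\longmapsto\frac{\mu+KF(\mu)}{1+K}.
\end{equation}
It is smooth because $F_j$ vanishes near $\{\mu_j=0\}$. We have
\[
\Psi_K^*\omega_0=\frac{\omega_0+K\eta_F}{1+K},
\]
so $\Psi_K$ is a local diffeomorphism. It is proper because $F$ is bounded. Hence it is a diffeomorphism.

By (ii), $\Psi_K(\partial X_{\Omega'})$ is disjoint from $\op{int}X_{\Omega_K}$. The latter set is connected and contains $\Psi_K(0)=0$, so it lies in $\Psi_K(X_{\Omega'})$. Thus $\varphi\circ\Psi_K^{-1}$ is a symplectic embedding of $\op{int}X_{\Omega_K}$ into $(M\setminus D,\omega_K)$. Now apply Moser's theorem.
\end{proof}

\section{Proofs of the main theorems}
\label{sec:proof}

\subsection{Embeddings into the ball}

\begin{proof}[Proof of Theorem~\ref{thm:ball}.]
Let $\varphi$ be an embedding of $X_\Omega$ into $U=\op{int}B(3)$. Steps 1--4 show that $[\varphi]=[\varphi_k]$ for some $k\in\mc{K}(\Omega)$. Step 5 shows that these classes are distinct.

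{\em Step 1: the planes.\/} Choose $\epsilon>0$ so that $\varphi$ is defined near $X_{e^{3\epsilon}\Omega}$. Let $L$ be given by Proposition~\ref{prop:exists} with $1+\epsilon_0=e^{2\epsilon}$. Choose an $L$-round region $\Omega_1$ with
\[
e^{2\epsilon}\Omega\subset\Omega_1\subset e^{3\epsilon}\Omega,
\]
and an admissible $J$ for $\Omega_1$. By Propositions~\ref{prop:exists} and \ref{prop:family}, there is a circle of $k$-planes for some $k$. Lemma~\ref{lem:basic}(a) gives $h_{\Omega_1}(v_k)\le3e_k$, so $k\in\mc{K}(\Omega)$. Write $v_k=(p,q)$.

We can assume that $D$ is transverse to all of these planes. Indeed, $J$ is standard near $D$, and there the complex lines tangent to some plane are the image of a three-manifold in the four-manifold of all lines. By Sard's theorem, some line $D'$ close to $D$ is tangent to none of them. Apply a unitary transformation close to the identity which takes $D'$ to $D$. This does not change $[\varphi]$. Each plane now meets $D$ positively in exactly $e_k$ points.

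{\em Step 2: a standard form inside the domain.\/} Apply Lemma~\ref{lem:straighten} to $\Omega_1$. Let $\mu_*$ be the point where $\langle v_k,\cdot\rangle$ attains its maximum on $\Omega_1$. In $X_{\rho\Omega_1}$, the straightened planes lie over the segment from $0$ to $\rho\mu_*$.

Choose $e^{-2\epsilon}<s_1<s_2<\rho$, and define
\[
\Omega'=\rho\Omega_1\cap\{\langle v_k,\mu\rangle\le s_1\langle v_k,\mu_*\rangle\}.
\]
Then $X_\Omega\subset\op{int}X_{\Omega'}$, and $\Omega'$ has a flat edge with normal $v_k$.

Bend the planes by replacing the segment from $0$ to $s_2\mu_*$ with the curve
\[
\Gamma=\{\mu_1^q/\mu_2^p=\op{const}\}
\]
through $s_2\mu_*$. Round the corner outside $\Omega'$. Both coordinates increase along $\Gamma$, so this is allowed, and $\Gamma$ leaves $\Omega'$ through the interior of the flat edge. In a neighborhood of $X_{\Omega'}$, the planes are now the level sets over the unit circle of a function
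\[
w=\op{const}\cdot z_1^q/z_2^p.
\]

The parts of the planes outside $\varphi(\op{int}X_{\Omega'})$ are disks, which foliate a compact embedded solid torus $S$. Using a tubular neighborhood, extend $w$ to a submersion from a neighborhood of $S$ to $\C^*$, such that the disks are the fibers over the unit circle. Choose $\kappa>0$ so small that the fibers over the annulus $\left|\log|w|^2\right|\le\kappa$ are symplectic, meet $D$ transversely and positively, and enter $\varphi(X_{\Omega'})$ only over the flat edge, where $w$ is given by the formula above.

{\em Step 3: the form $\eta$.\/} Let $\widetilde{\max}$ be a regularized maximum of three variables. This is a smooth convex nondecreasing function, which commutes with adding a constant to all variables, and which is independent of any variable that is at least $\kappa$ below the largest one. Define
\[
u=\frac{3}{e_k}\,\widetilde{\max}\big(q\log\mu_1+c_1,\;p\log\mu_2+c_2,\;0\big),\qquad F_j=\frac{\partial u}{\partial\log\mu_j}.
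\]
Here $c_1,c_2$ are chosen so that the first two variables differ by $\log|w|^2$, and so large that the third variable has no effect near the outer boundary of $\Omega'$.

The function $u$ is smooth and plurisubharmonic on $\C^2$. So $\eta_F$, which is a positive multiple of $i\partial\bar\partial u$, is semipositive. Also $F_j=0$ near $\{\mu_j=0\}$. The values of $F$ lie in the triangle with vertices $(0,0)$, $(3q/e_k,0)$ and $(0,3p/e_k)$, which is $T_k$.

Near the outer boundary of $\Omega'$ we have
\[
F=\frac{3}{e_k}\big(qG,\;p(1-G)\big),
\]
where $G$ is a nondecreasing function of $\log|w|^2$, equal to $0$ below $-\kappa$ and to $1$ above $\kappa$. On the flat edge, condition (ii) of Lemma~\ref{lem:inflate} holds with $v=v_k$. On the part of the outer boundary to the right of the flat edge, $F=(3q/e_k,0)$. Every outward normal $v$ there has $v_1/v_2\ge p/q$, so $\langle v,\cdot\rangle$ attains its maximum on $T_k$ at this vertex. The part to the left is symmetric. Thus (ii) holds with $\Delta=T_k$.

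In the same region,
\[
\eta_F=\frac{3}{e_k}\,dG\wedge(q\,d\theta_1-p\,d\theta_2)=w^*\eta_0,
\]
where $\eta_0$ is a nonnegative $2$-form on the annulus with total integral $3/e_k$. Define $\eta$ to be $\varphi_*\eta_F$ on $\varphi(X_{\Omega'})$, to be $w^*\eta_0$ near $S$, and to be zero elsewhere.

Near $S$ we have $\eta\wedge\eta=0$. We also have $\eta\wedge\omega\ge0$ there, because the fibers of $w$ are symplectic and the sign is correct near $\partial S$. By Step 2 we have $\eta|_D\ge0$, and
\[
\int_D\eta=e_k\cdot\frac{3}{e_k}=3.
\]
So $[\eta]=[\omega]$, and condition (i) holds.

{\em Step 4: the isotopy.\/} Lemma~\ref{lem:inflate} gives embeddings of $\op{int}X_{\Omega_K}$, where $\Omega_K=(\Omega'+KT_k)/(1+K)$. Since $X_\Omega$ lies in the interiors of both $X_{\Omega'}$ and $X_{T_k}$, convexity implies that all of these domains contain a fixed neighborhood of $X_\Omega$. So we obtain an isotopy of $\varphi$.

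Choose $\lambda<1$ with $\Omega\subset\lambda T_k$. If $K/(1+K)>\lambda$, then $X_{\lambda T_k}\subset\op{int}X_{\Omega_K}$. Hence $\varphi$ is isotopic to the restriction of an embedding of $X_{\lambda T_k}$. That is, $[\varphi]=[\varphi_k]$.

{\em Step 5: distinctness.\/} Suppose that $[\varphi_k]=[\varphi_l]$. Choose $\lambda<1$ which satisfies Lemma~\ref{lem:fib}(b) for both $k$ and $l$, and such that $X_\Omega$ lies in the interiors of $X_{\lambda T_k}$ and $X_{\lambda T_l}$. After a Hamiltonian isotopy, we have embeddings of these two ellipsoids which agree with a single embedding $\varphi$ on a neighborhood of $X_\Omega$.

Let $L=3\max(e_k,e_l)$. Choose an $L$-round region $\Omega_1$, with $(1,1)$ in its interior, such that $X_{\Omega_1}$ lies in this neighborhood and in the interiors of both ellipsoids. Let $W$ be the completed complement of $\varphi(X_{\Omega_1})$. We claim that $W$ contains a $k$-plane for some admissible $J$.

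Apply the first paragraph of Step 1 to the embedding of $X_{\lambda T_k}$. It produces a $j$-plane outside a slightly larger round domain, where $\lambda T_k\subset T_j$. By the choice of $\lambda$ we have $j=k$. Straighten this plane by Lemma~\ref{lem:straighten}, so that it is a cone in a neighborhood of $X_{\lambda T_k}$.

Now bend the cone. Let the path run, with $\langle v_k,\mu\rangle$ decreasing, from the original ray to the point of $\Omega_1$ where $\langle v_k,\cdot\rangle$ is maximal, and let it be radial near that point. This path meets $\Omega_1$ only at its endpoint. Attaching a trivial half-cylinder gives an embedded symplectic plane in $W$, which is complex near $D$. It is holomorphic for some admissible $J$, and so it is a $k$-plane.

In the same way, $W$ contains an $l$-plane for some admissible $J$. Proposition~\ref{prop:family}(b) implies that $k=l$.
\end{proof}

\subsection{Embeddings into the cube}

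\begin{proof}[Proof of Theorem~\ref{thm:cube}.]
Restricting to $P(4/3,4/3)$ and using \eqref{eqn:fhw} shows that $\iota$ and $r\circ\iota$ are not isotopic. Now let $M=S^2\times S^2$, and let $\varphi$ be any embedding of $X_\Omega$ into $U$. We use three steps.

{\em Step 1: two spheres.\/} Choose $\epsilon>0$ and a $4$-round region $\Omega_1\supset e^{2\epsilon}\Omega$ such that $\varphi$ is defined near $X_{\Omega_1}$. Apply Proposition~\ref{prop:key} to $Z=F_1+F_2$.

Since $c(C_j)=1$, no $C_j$ is closed. By positivity of intersections with $D$, each class $[C_j]$ is then a nonzero combination of $F_1$ and $F_2$ with nonnegative coefficients. A curve in the class $F_1+F_2$ would have ends $\alpha$ with $c(\alpha)=3$. Since $(4/3,4/3)\in\op{int}\Omega_1$, this gives $\mc{A}(\alpha)>4$, contradicting Lemma~\ref{lem:basic}(a).

So there are two curves $C_1$ and $C_2$, in the classes $F_1$ and $F_2$. Their orbit sets have $c=1$, so each is a single orbit of type $(1,0)$ or $(0,1)$. Thus $Q(C_j,C_j)=0$, and both curves are embedded planes. The equation $Q(C_1,C_2)=0$ shows that they are disjoint and that their ends have different types. Lemma~\ref{lem:basic}(a) now gives $\Omega\subset[0,2)^2$.

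After replacing $\varphi$ by $r\circ\varphi$ if necessary, $C_1$ has its end on $\{z_2=0\}$. We will show that $\varphi$ is then isotopic to $\iota$.

Lemma~\ref{lem:straighten} turns the planes into embedded symplectic spheres $\Sigma_1$ and $\Sigma_2$ of square zero. They meet $\varphi(X_{\rho\Omega_1})$ in the images of $\{z_2=0\}$ and $\{z_1=0\}$, and they meet each other only at $\varphi(0)$. Each meets one component of $D$ once, transversely and positively, and misses the other.

{\em Step 2: inflation.\/} Let $\Omega'$ be obtained from $\rho\Omega_1$ by cutting off its two corners on the axes along a vertical and a horizontal line, keeping $X_\Omega\subset\op{int}X_{\Omega'}$.

The normal bundles of the spheres are trivial. So $z_2\circ\varphi^{-1}$ extends from $\varphi(X_{\Omega'})$ to a submersion $w_2$ near $\Sigma_1$ with zero set $\Sigma_1$. Likewise $z_1\circ\varphi^{-1}$ extends to a submersion $w_1$ near $\Sigma_2$. For small $\kappa>0$, the tubes $\{\pi|w_j|^2\le\kappa\}$ are fibered by symplectic spheres which meet $D$ as above. They meet $\varphi(X_{\Omega'})$ in the images of $\{\mu_j\le\kappa\}$, and they meet each other in $\varphi(P(\kappa,\kappa))$.

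Let $G_0:\R_{\ge0}\to[0,2]$ be smooth and nondecreasing, equal to $0$ near $0$ and to $2$ on $[\kappa/2,\infty)$. Define
\[
\eta_0=d\big(G_0(\pi|z|^2)\,d\theta\big),\qquad \eta=w_1^*\eta_0+w_2^*\eta_0,\qquad F=(G_0(\mu_1),G_0(\mu_2)),
\]
where $\eta_0$ is a form on $\C$. The hypotheses of Lemma~\ref{lem:inflate} hold with $\Delta=[0,2]^2$. Indeed, $\eta$ has integral $2$ on both $F_1$ and $F_2$. Also $F=(2,2)$ at all outer boundary points except near the axes. Those points lie on the two new edges, where we can take $v=(1,0)$ or $v=(0,1)$.

Since $\Omega\subset[0,2)^2$, equation \eqref{eqn:Psi} shows that we can fix $K_0$ so large that
\begin{equation}
\label{eqn:tiny}
\Psi_{K_0}^{-1}(X_\Omega)\subset\op{int}P(\kappa,\kappa).
\end{equation}

{\em Step 3: comparison with the product.\/} The fibers of the two tubes and the components of $D$ meet transversely and positively. So there is an $\omega$-tame almost complex structure on $M$ for which they are all holomorphic. By Gromov \cite{gromov}, see \cite[\S9.4]{msal}, the holomorphic spheres in the classes $F_2$ and $F_1$ form two transverse foliations, and projection to the two leaf spaces is a diffeomorphism
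\[
H=(H_1,H_2):M\longrightarrow S^2\times S^2.
\]
Regard $S^2$ as the one point compactification of the open disk of area $2$. We can identify the leaf spaces with $S^2$ so that $H_j=w_j$ on the $j^{th}$ tube, and so that $H$ preserves each component of $D$. Then $H\circ\varphi$ is the identity on $P(\kappa,\kappa)$.

Consider the cohomologous forms
\[
\omega_{t,K}=\frac{(1-t)\omega+tH^*\omega+K\eta}{1+K},\qquad 0\le t\le1,\quad K\ge0.
\]
The form $\omega$ is positive on the leaves of both foliations. The forms $H^*\omega$ and $\eta$ are sums of pullbacks of area forms from the two leaf spaces, positive in the first case and nonnegative in the second. Hence every $\omega_{t,K}$ is symplectic. The components of $D$ are symplectic and orthogonal for each of these forms, and the restriction to $\varphi(P(\kappa,\kappa))$ does not depend on $t$.

Move $(t,K)$ along the segments from $(0,0)$ to $(0,K_0)$ to $(1,K_0)$ to $(1,0)$. We embed $X_\Omega$ into $(M\setminus D,\omega_{t,K})$ as follows.
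\begin{itemize}
\item On the first segment, use $\varphi\circ\Psi_K^{-1}$.
\item On the second segment, use the fixed map $\varphi\circ\Psi_{K_0}^{-1}$. By \eqref{eqn:tiny} it is symplectic for all $t$, and it equals $H^{-1}\circ\Psi_{K_0}^{-1}$.
\item On the third segment, use $H^{-1}\circ\Psi_K^{-1}$. This is defined because $\Psi_K$ preserves $\op{int}P(2,2)$.
\end{itemize}
By Moser's theorem, $\varphi$ is isotopic to $\chi\circ\iota$, where $\chi$ is a symplectomorphism of $(M,\omega)$ which preserves each component of $D$. The group of such symplectomorphisms is connected \cite{gromov,abreu}. Hence $\varphi$ is isotopic to $\iota$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abreu} M. Abreu, {\em Topology of symplectomorphism groups of $S^2\times S^2$\/}, Invent. Math. 131 (1998).

\bibitem{behwz} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki and E. Zehnder, {\em Compactness results in symplectic field theory\/}, Geom. Topol. 7 (2003).

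\bibitem{bms} J. Brendel, G. Mikhalkin and F. Schlenk, {\em Symplectically knotted cubes\/}, preprint.

\bibitem{coyne} T. Coyne, {\em Obstructions in symplectic embedding problems for four-dimensional convex toric domains\/}, arXiv:2610.07530.

\bibitem{cg} D. Cristofaro-Gardiner, {\em Symplectic embeddings from concave toric domains into convex ones\/}, J. Differential Geom. 112 (2019).

\bibitem{dgi} G. Dimitroglou Rizell, E. Goodman and A. Ivrii, {\em Lagrangian isotopy of tori in $S^2\times S^2$ and $\C P^2$\/}, Geom. Funct. Anal. 26 (2016).

\bibitem{fhw} A. Floer, H. Hofer and K. Wysocki, {\em Applications of symplectic homology I\/}, Math. Z. 217 (1994).

\bibitem{gromov} M. Gromov, {\em Pseudo holomorphic curves in symplectic manifolds\/}, Invent. Math. 82 (1985).

\bibitem{gu} J. Gutt and M. Usher, {\em Symplectically knotted codimension-zero embeddings of domains in $\R^4$\/}, Duke Math. J. 168 (2019).

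\bibitem{hind} R. Hind, {\em Symplectic folding and nonisotopic polydisks\/}, Algebr. Geom. Topol. 13 (2013).

\bibitem{hl} R. Hind and S. Lisi, {\em Symplectic embeddings of polydisks\/}, Selecta Math. 21 (2015).

\bibitem{hwz} H. Hofer, K. Wysocki and E. Zehnder, {\em Properties of pseudo-holomorphic curves in symplectisations II\/}, Geom. Funct. Anal. 5 (1995).

\bibitem{bn} M. Hutchings, {\em Lecture notes on embedded contact homology\/}, in Contact and symplectic topology, Bolyai Soc. Math. Stud. 26 (2014).

\bibitem{beyond} M. Hutchings, {\em Beyond ECH capacities\/}, Geom. Topol. 20 (2016).

\bibitem{elementary} M. Hutchings, {\em An elementary alternative to ECH capacities\/}, Proc. Natl. Acad. Sci. USA 119 (2022).

\bibitem{def} D. McDuff, {\em From symplectic deformation to isotopy\/}, in Topics in symplectic 4-manifolds, Int. Press, 1998.

\bibitem{mcd} D. McDuff, {\em Symplectic embeddings of 4-dimensional ellipsoids\/}, J. Topol. 2 (2009); erratum, J. Topol. 8 (2015).

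\bibitem{mo} D. McDuff and E. Opshtein, {\em Nongeneric $J$-holomorphic curves and singular inflation\/}, Algebr. Geom. Topol. 15 (2015).

\bibitem{msal} D. McDuff and D. Salamon, {\em $J$-holomorphic curves and symplectic topology\/}, 2nd ed., AMS, 2012.

\bibitem{ms} D. McDuff and F. Schlenk, {\em The embedding capacity of 4-dimensional symplectic ellipsoids\/}, Ann. of Math. 175 (2012).

\bibitem{msi} D. McDuff and K. Siegel, {\em Singular algebraic curves and infinite symplectic staircases\/}, preprint, 2024.

\bibitem{orevkov} S. Orevkov, {\em On rational cuspidal curves I\/}, Math. Ann. 324 (2002).

\bibitem{siefring} R. Siefring, {\em Relative asymptotic behavior of pseudoholomorphic half-cylinders\/}, Comm. Pure Appl. Math. 61 (2008).

\bibitem{taubes} C. H. Taubes, {\em SW $\Rightarrow$ Gr: from the Seiberg-Witten equations to pseudo-holomorphic curves\/}, J. Amer. Math. Soc. 9 (1996).

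\bibitem{wendl} C. Wendl, {\em Automatic transversality and orbifolds of punctured holomorphic curves in dimension four\/}, Comment. Math. Helv. 85 (2010).

\end{thebibliography}

\end{document}
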